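\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,a4wide}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\ddd}{\mathrm{d}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\tM}{\widetilde M}

\title{Orthogonal separation of variables on closed manifolds: St\"ackel systems and products of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify orthogonal separations of variables for geodesic flows on closed Riemannian manifolds of any dimension, with no assumptions on singular points. We first find normal forms for the separating web near an arbitrary point. Next, we show that the manifold is finitely covered by a product of spheres and that the web is that of a product of round spheres and a Euclidean space. The metric and its integrals are obtained from this product by a St\"ackel transform. As an application, an irreducible symmetric space of compact type with local orthogonal separating coordinates has constant curvature.
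\end{abstract}

\section{Introduction}

A metric on an $n$-manifold admits orthogonal separation of variables when its geodesic flow has $n$ commuting quadratic integrals with a common eigenbasis. Near a generic point, such {\it St\"ackel systems} were described by St\"ackel and Eisenhart \cite{St,Ei}. They also appear in other subjects, for instance as finite-dimensional reductions of weakly nonlinear systems of hydrodynamic type \cite{FF}. Bolsinov, Konyaev and Matveev \cite{BKM} study this relation for metrics geodesically compatible with a $\mathrm{gl}$-regular Nijenhuis operator. They stress that their existence theorem is local and that global questions depend on the points where eigenvalues collide. The present paper treats the global question for all Riemannian St\"ackel systems: which closed manifolds carry them, and what are they?

For surfaces the answer is due to Kolokoltsov, Kiyohara, and Babenko and Nekhoroshev \cite{Ko,Ki1,BN}. In higher dimensions, the closest work is Kiyohara's memoir \cite{Ki2}, where St\"ackel systems are called Liouville manifolds. It studies their global structure under a non-degeneracy condition, properness, which already excludes polar coordinates, and it classifies the proper systems of rank one. Complete answers are also known for constant curvature \cite{KM2,SV,BKM2} and for symmetric spaces of rank one \cite{BDMN}. For systems coming from geodesic equivalence, topological restrictions are found in \cite{KrM}, and the expectation that only products of spheres occur in that class is due to Matveev. The general obstructions to integrability, from Taimanov's theorem \cite{Ta} to the recent vanishing theorems for entropy \cite{CJ,LLZ}, cannot exclude manifolds such as $\mathbb CP^n$, which do carry integrable geodesic flows.

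Theorem \ref{thm:local} below describes the separating web near every point. Theorem \ref{thm:global}, the main result, determines the manifold and the web, and Theorem \ref{thm:metrics} determines the metrics. Theorem \ref{thm:sym} gives consequences for local separation on analytic manifolds.

\subsection{Definitions and results}

All objects are $C^\infty$, manifolds are connected, and metrics are positive definite. We identify a function on $T^*M$ that is quadratic in momenta with a contravariant tensor and with a self-adjoint operator. Put $H=g^{ij}p_ip_j$.

A {\it St\"ackel system} on $(M^n,g)$ is an $n$-dimensional real vector space $\K\ni H$ of quadratic functions that Poisson commute and also commute as operators. The joint eigenspaces of $\K$ in $T_xM$ are the {\it blocks} at $x$. A point is {\it regular} if all blocks are lines, and {\it singular} otherwise. Regular points form an open dense set (Lemma \ref{l:dim}). The collection of eigenlines over this set is the {\it web} of $\K$.

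We use the St\"ackel--Eisenhart theorem in the following form \cite{Ei,KM1,Ki2,AM}. Near a regular point there are coordinates in which every $K\in\K$ is diagonal, and the unique element $\varphi_i\in\K$ whose value at $x$ is $p_i^2$ depends only on $x^i$. Thus we have the identity in $\K$
\begin{equation}\label{eq:st}
K=\sum_i K^{ii}(x)\,\varphi_i(x^i).
\end{equation}
Conversely, the functions $K_b$ defined by $p_i^2=\sum_b\varphi_{ib}(x^i)K_b$, with an invertible matrix $(\varphi_{ib})$, Poisson commute.

The St\"ackel systems of the round sphere were found by Kalnins and Miller \cite{KM2}, see also \cite{SV}. Write a point of the unit sphere as $(z_0,\dots,z_k)\in\R^{m_0}\oplus\dots\oplus\R^{m_k}$, choose $a_0<\dots<a_k$, and define $\lambda_i\in[a_{i-1},a_i]$ by
\begin{equation}\label{eq:ell}
|z_c|^2=\frac{\prod_{i=1}^k(a_c-\lambda_i)}{\prod_{c'\ne c}(a_c-a_{c'})}.
\end{equation}
Given St\"ackel systems on the round spheres $S^{m_c-1}$, there is a St\"ackel system on the big sphere that contains them. Its separating coordinates are $\lambda_1,\dots,\lambda_k$ together with those of the points $z_c/|z_c|$. All systems on round spheres arise recursively in this way.

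We regard a system $\Ss$ on the round $S^{m-1}$ as a space of quadratic forms in $z\wedge p_z$, $z\in\R^m$. It contains the round cometric $C=|z\wedge p_z|^2$. For $m=1$ we put $\Ss=0$. Consider three {\it models} on Euclidean spaces.
\begin{itemize}
\item The {\it line} $\R$, with the system $\R H$.
\item The {\it cone} $\R^m$, $m\ge2$, with the system $\R H\oplus\Ss$. Its separating coordinates are $|z|$ and those of $z/|z|$.
\item The {\it paraboloid} $\R\times\R^m\ni(y,z)$, $m\ge1$, with the system $\R H\oplus\R P\oplus\Ss$, where $P=\langle p_z,\,p_yz-yp_z\rangle$. Its separating coordinates are $\lambda^\pm=y\pm\sqrt{y^2+|z|^2}$ and those of $z/|z|$.
\end{itemize}
The coordinates of $z/|z|$ are called {\it angular}, and the others {\it radial}.

\begin{Theorem}\label{thm:local}
Every point of a manifold with a St\"ackel system is the centre of a chart that takes the web to a product of model webs. The factors correspond to the blocks at this point.
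\end{Theorem}

Let $X=S^{n_1}\times\dots\times S^{n_q}\times\R^l$, with $n_i\ge2$, be a product of round spheres and a Euclidean space. A {\it standard system} on $X$ is a direct sum of St\"ackel systems of the spheres and the span of $p_1^2,\dots,p_l^2$.

\begin{Theorem}\label{thm:global}
Let $\K$ be a St\"ackel system on a closed manifold $M$. Then there is a diffeomorphism of the universal cover $\tM$ onto some $X$ that takes the web of $\K$ to the web of a standard system $\K^*$, and a finite index subgroup of $\pi_1(M)$ to a group of isometries. In particular, a finite cover of $M$ is diffeomorphic to
$$S^{n_1}\times\dots\times S^{n_q}\times T^l .$$
\end{Theorem}

\begin{Remark}{\rm
Thus a closed simply connected manifold carries a St\"ackel system if and only if it is diffeomorphic to a product of standard spheres. No metric on an exotic sphere, or on $\mathbb CP^n$ or $\mathbb HP^n$ with $n\ge2$, has one. Orthogonality is essential, since the Fubini--Study metric separates in non-orthogonal coordinates \cite{BKW}.
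}\end{Remark}

Let $K_1^*,\dots,K_n^*$ be a basis of $\K^*$. A {\it separable potential} is a column of smooth functions $U_1,\dots,U_n$ on $X$ such that the functions $K_a^*+U_a$ Poisson commute. At regular points this means that $U_a=\sum_i(K_a^*)^{ii}f_i(x^i)$ for some functions $f_i$ of one variable.

\begin{Theorem}\label{thm:metrics}
Under the diffeomorphism of Theorem \ref{thm:global}, any basis $K_1,\dots,K_n$ of $\K$ satisfies
\begin{equation}\label{eq:U}
K_a^*=\sum_bU_{ab}K_b,
\end{equation}
where $U$ is a smooth, everywhere invertible matrix whose columns are separable potentials. Conversely, for any such matrix the functions $K_b$ defined by \eqref{eq:U} span a St\"ackel system for each positive definite element of their span.
\end{Theorem}

Formula \eqref{eq:U} is the generalised St\"ackel transform \cite{SB}, and the converse statement is classical. The new point is that it gives all systems on closed manifolds, including their singular points.

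\begin{Theorem}\label{thm:sym}
Let $M$ be a closed simply connected real analytic Riemannian manifold that admits orthogonal separating coordinates on some open set. Then $M$ is diffeomorphic to a product of spheres. If $M$ is an irreducible symmetric space, then it has constant curvature.
\end{Theorem}

\section{Proof of Theorem \ref{thm:local}}

We use two standard facts about quadratic Killing tensors. Such a tensor is determined by its 2-jet at a point. On a Euclidean space, a Killing tensor with homogeneous quadratic coefficients is a quadratic form in $x\wedge p$. The first lemma is also known, compare \cite{AM}.

\begin{Lemma}\label{l:dim}
A space $\K$ of Killing tensors on $M^n$ that commute as operators has dimension at most $n$. If $\dim\K=n$, then regular points are dense, and at each of them evaluation maps $\K$ isomorphically onto the diagonal tensors.
\end{Lemma}

\begin{proof}
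The blocks are smooth distributions on the open dense set where their number is locally constant. Let $\xi,\eta$ be unit fields in blocks on which $K$ has eigenvalues $\mu,\nu$. The Killing equation gives $\xi(\nu)=0$ if the blocks coincide, and $\xi(\nu)=2(\mu-\nu)g(\nabla_\eta\eta,\xi)$ otherwise. This is a closed linear system for the eigenvalues. So if $K$ vanishes at a point of this set, it vanishes nearby, and hence everywhere. Both claims follow.
\end{proof}

Let $N$ be a submanifold in which regular points are dense, and suppose that at these points $TN$ is a sum of eigenlines. Then $\K$ restricts to a St\"ackel system on $N$. Indeed, the commutation relations $K^{ii}\partial_iK'^{jj}=K'^{ii}\partial_iK^{jj}$ restrict to $N$, and Lemma \ref{l:dim} gives the dimension.

For a set $J$ of indices, let $\K_J$ consist of those $K$ with $K^{ii}\equiv0$ for all $i\notin J$. We call $J$ {\it closed} if $\dim\K_J=|J|$ or, equivalently, if $\varphi_j\in\K_J$ for all $j\in J$. Unions and intersections of closed sets are closed. For a closed $J$, identity \eqref{eq:st} and its reduction modulo $\K_J$ give:
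\begin{itemize}
\item[(C1)] the components of $K\in\K_J$ depend only on the coordinates $x^j$, $j\in J$;
\item[(C2)] for any $K\in\K$, the components $K^{ii}$, $i\notin J$, and the element $\sum_{j\in J}K^{jj}\varphi_j$ of $\K_J$ do not depend on these coordinates.
\end{itemize}

Fix a point $x$. The leading terms of the Taylor expansions at $x$ of elements of $\K$ span a graded space $\widehat\K$ of tensors on $T_xM$, of degrees $0,1,2$. It has dimension $n$ and is the limit of $\K$ under rescaling. Hence it is a St\"ackel system on the Euclidean space $T_xM$, and the rescaled webs converge to its web near its regular points.

\begin{Lemma}\label{l:cone}
The system $\widehat\K$ is a direct sum of models, one on each block.
\end{Lemma}

\begin{proof}
An element of $\widehat\K$ commutes with those of degree $0$, so it is block diagonal: $K=\sum_aK_a(x,p_a)$. Separating the equation $\{H,K\}=0$ by degrees in the momenta $p_a$, we see that $K_a$ is a Killing tensor on the $a$-th block. By Lemma \ref{l:dim} and a count of dimensions, $\widehat\K$ is a direct sum of St\"ackel systems on the blocks.

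Let $\LL=\R H\oplus\LL_1\oplus\LL_2$ be one of them. Dilations preserve its web. So on a suitable open set there are separating coordinates in which the Euler field is $E=\partial_1+\dots+\partial_s$. Dilation by $e^t$ multiplies elements of degree $k$ by $e^{(2-k)t}$. Therefore
\begin{equation}\label{eq:hom}
\varphi_i=b_ie^{2x^i}H+e^{x^i}B_i+C_i\quad(i\le s),\qquad \varphi_j\in\LL_2\quad(j>s),
\end{equation}
with constant $b_i\in\R$, $B_i\in\LL_1$, $C_i\in\LL_2$. The operators in $\LL_2$ annihilate $E$, and hence $\partial_1,\dots,\partial_s$. So the set $\{j>s\}$ is closed, its space is $\LL_2$, and $\dim\LL_1=s-1$. By (C2), the leaves tangent to $\partial_1,\dots,\partial_s$ are totally geodesic, and hence flat.

The $B_i$ span $\LL_1$, so they satisfy exactly one linear relation. By \eqref{eq:st} with $K=H$, it is $\sum g^{ii}e^{x^i}B_i=0$. Its coefficients are positive, and shifts of the $x^i$ make them equal. The $H$-component of \eqref{eq:st} now gives $g_{ii}=e^{x^i}\sum_kb_ke^{x^k}$ for $i\le s$. The form $g(E,\cdot)$ is closed, so all $b_k$ are equal, and they are positive. In coordinates $w_i=\mathrm{const}\cdot e^{x^i/2}$ the metric of the leaves is $|w|^2|\ddd w|^2$. It is flat only for $s\le2$.

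If $s=1$, then $\LL=\R H\oplus\LL_2$. The tensor $C$ commutes with $\LL$ and so belongs to it by Lemma \ref{l:dim}. We get a line or a cone.

Let $s=2$. Then $y=(w_1^2-w_2^2)/2$ and $\rho=w_1w_2$ are Cartesian coordinates on the leaves. For $j>2$, flatness implies that $h_j=|\partial_j|$ is affine along the leaves. By homogeneity it is linear in $y,\rho$, that is, a quadratic form in $w$. The $\LL_2$-component of \eqref{eq:st} gives
$$h_j^2\,(c_1w_2^2+c_2w_1^2)=w_1^2w_2^2\,(w_1^2+w_2^2),$$
with $c_1,c_2$ constant on each leaf. Hence $h_j$ is proportional to $\rho$, and the metric is $\ddd y^2+\ddd\rho^2+\rho^2g'$, with $g'$ independent of $y,\rho$. So $y$ is a linear function and $\rho=|z|$ is the distance from the $y$-axis. By (C1), the elements of $\LL_2$ are forms in $z\wedge p_z$. The Killing tensors $P$ and $C$ are diagonal, so they belong to $\LL$ by Lemma \ref{l:dim}. We get a paraboloid.
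\end{proof}

In a cone or a paraboloid, the directions of the eigenlines are dense among all directions. Thus {\it every direction in a block at $x$ is a limit of eigenlines}. It follows that the web determines the blocks, and that $x$ is regular exactly when the eigenlines extend continuously to $x$.

\begin{Lemma}\label{l:sing}
The singular set $S$ has Hausdorff dimension at most $n-2$. In particular, the regular part of any connected open set is connected.
\end{Lemma}

\begin{proof}
This is Federer's dimension reduction \cite[\S3 and Appendix A]{Si}, with induction on $n$. A point of a model can be singular only if it is the origin, or if $m\ge2$ and either $z=0$ or $z/|z|$ is singular for $\Ss$. So the claim holds for every $\widehat\K$.

Suppose that $\mathcal H^\sigma(S)>0$ for some $\sigma>n-2$. Then there is $x\in S$ with $\limsup_{r\to0}r^{-\sigma}\mathcal H_\infty^\sigma(S\cap B_r(x))>0$. The rescalings of $S$ at $x$ accumulate only on the singular set of $\widehat\K$. That set therefore has positive $\mathcal H^\sigma_\infty$-content, a contradiction.
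\end{proof}

The next lemma is an analogue of the linearisation of a Killing field at a zero. Compare the top slot tensors on symmetric spaces in \cite{MN}.

\begin{Lemma}\label{l:exp}
Let a Killing tensor $K$ vanish to second order at $x$, with leading term $\widehat K$. Then $K_{\exp v}=(\ddd\exp_v)_*\widehat K_v$ for every $v$ in the domain of $\exp=\exp_x$.
\end{Lemma}

\begin{proof}
The function $K$ and its differential vanish on $T_x^*M$, and hence along the trajectory over $\exp(tv)$. Half of its Hessian is thus a quadratic form on Jacobi fields $Y$, independent of $t$. At $t=0$ it equals $\widehat K_{Y(0)}(v,v)=\widehat K_v(Y(0),Y(0))$, because $\widehat K$ is a form in $x\wedge p$. If $Y(1)=0$ and $Y'(1)=\xi$, then at $t=1$ it equals $K_{\exp v}(\xi,\xi)$. The Wronskian of this $Y$ with the Jacobi fields vanishing at $t=0$ is constant, which gives $Y(0)=-(\ddd\exp_v)^*\xi$.
\end{proof}

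We now prove the theorem.

{\it Step 1: reduction to one block.} Near $x$ the blocks at $x$ extend to smooth $\K$-invariant distributions $D_a$. All their sums are integrable, as this holds at regular points. So there are coordinates $(x_a)$, $x_a\in\R^{\dim D_a}$, in which the $D_a$ are coordinate subspaces. Write $x'$ for the coordinates other than $x_a$.

Along a segment of regular points on which $x_a$ is constant, the eigenlines in $D_a$ are constant. By Lemma \ref{l:sing}, almost every parallel translate of a given segment consists of regular points. By continuity, the operators $K|_{D_a}(x_a,x')$, for all $K$ and all $x'$, commute with each other. So the web is a product of webs on the factors. By the remark after Lemma \ref{l:cone}, the regular set is a product too.

Fix a regular value of $x'$. The corresponding leaf of $D_a$ carries a St\"ackel system whose web is the $a$-th factor. At $x_a=0$ it has a single block. We may therefore assume that $T_xM$ is one block, of dimension at least two.

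{\it Step 2: angular directions.} Use normal coordinates. By Lemma \ref{l:exp}, $\K$ contains the space $\Ss$ of the model. At a regular point, the values of $\Ss$ form an $(m-1)$-dimensional space of diagonal tensors, tangent to the orbit of $O(m)$. So they are all the diagonal tensors on a set of $m-1$ eigenlines. These eigenlines are the images of the elements of rank one, so they are the angular eigenlines of the model. Their indices form a closed set. For a cone, the remaining eigenline is radial by the Gauss lemma, and we are done.

{\it Step 3: the paraboloid with $m=1$.} In an isothermal coordinate $w$, the $(2,0)$-part $f\,\partial_w^2$ of a Killing tensor is holomorphic \cite{Ko}. For the tensor with leading term $P$, the function $f$ has a simple zero. So there is a unique holomorphic coordinate $w'=y'+i\rho'$ in which this part equals $w'\partial_{w'}^2$. In the chart $(y',\rho')$ the web is the model one.

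{\it Step 4: the paraboloid with $m\ge2$.} Off the axis $z=0$, the orthogonal complement of the $O(m)$-orbits is integrable. It is a flat connection over a half-disc with coordinates $y$ and $\rho=|z|$. By the Gauss lemma, rays from the origin are horizontal. Hence parallel transport between two rays along the arc $y^2+\rho^2=r^2$ does not depend on $r$. Letting $r\to0$ shows that it is trivial. So the half-planes $z\in\R_+u$ are tangent to the two remaining eigenlines.

By (C2), the restrictions of the tensors of $\K$ to these half-planes do not depend on $u$. For generic $u$, the plane $z=\rho u$, $\rho\in\R$, thus carries a St\"ackel system that is invariant under $\rho\mapsto-\rho$. Apply Step 3 to it. By uniqueness of $w'$, the function $y'$ is even in $\rho$ and $\rho'$ is odd. By Whitney's theorem on even functions,
$$(y,z)\mapsto(y',\,|\rho'/\rho|\,z)$$
is a smooth chart. It has the required property, and Theorem \ref{thm:local} is proved. Note that this last change of chart preserves the tensors of $\Ss$.

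\section{Proof of Theorem \ref{thm:global}}

We work on $\tM$. In a chart of Theorem \ref{thm:local} the regular part is connected, and the eigenlines can be numbered consistently on it. Here we use induction on $n$ for the sphere $S^{m-1}$, which is simply connected or a circle. Since $\tM$ is simply connected, the eigenlines can be numbered by $1,\dots,n$ globally. Each block is then a set of indices, divided into radial and angular ones.

\subsection{Collapsing spheres}

Call $J\ne\emptyset$ {\it spherical} if it is the set of angular indices of a block at some point $x$. Then $|J|=m-1$. The space $\Ss$ of this block consists of leading terms of tensors that vanish to second order at $x$. Let $C_J$ be the one with leading term $C$.

For $v\in T_xM$, let $S_v$ be its $O(m)$-orbit and put $f=\exp_x|_{S_v}$. Unless it is a point, $S_v$ is a unit sphere for the cometric $C$. The map $\exp_x$ is onto, so Lemma \ref{l:exp} describes these tensors on all of $\tM$. In particular, each of them satisfies
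\begin{equation}\label{eq:dom}
|K|\le\mathrm{const}\cdot C_J,\qquad\text{and}\qquad \operatorname{im}C_J=\ddd f(TS_v)\ \text{ along }f(S_v).
\end{equation}
As in Step 2 above, at every regular point these tensors give all diagonal tensors on a set of $|J|$ eigenlines. This set of indices is locally constant, and near $x$ it is $J$. Hence {\it $J$ is closed on the whole regular set}, and the tensors in question form $\K_J$. On the leaves tangent to the eigenlines in $J$, the cometric $C_J$ is locally that of a unit sphere.

\begin{Lemma}\label{l:dich}
Let $J$ be spherical. At any point $o$, either $J$ is a union of blocks and $C_J$ is non-degenerate on them, or $J$ is contained in the set of angular indices of a single block and $C_J=0$ at $o$.
\end{Lemma}

\begin{proof}
The leading terms at $o$ of the elements of $\K_J$ span a graded space of dimension $|J|$. So $J$ is closed for $\widehat\K$. Suppose that $J$ contains a radial index of a block $a$. By \eqref{eq:hom}, this graded space then contains the cometric of the block. Thus $a\subset J$, and $C_J\ne0$ on $a$ by \eqref{eq:dom}.

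Consequently, the set $Z(o)$ of those $j\in J$ for which the eigenvalue of $C_J$ vanishes at $o$ is
$$Z(o)=\bigcup_{a\not\subset J}J\cap J_a,$$
where $J_a$ is the set of angular indices of $a$.

Write $o=f(v)$. We claim that $Z$ is constant on $f(S_v)$. In the chart at $o$, the tensor $C_J$ annihilates $\ddd|z_a|^2$ for each $a\not\subset J$ with $J_a\neq\emptyset$. By \eqref{eq:dom}, $z_a\circ f=0$ near $v$. Where $z_a=0$, the indices of $J_a$ share a block with a radial index of $a$, and that index is not in $J$. So $Z\circ f\supset Z(o)$ near $v$. The opposite inclusion holds by continuity. As $S_v$ is connected, the claim follows.

Suppose that $\emptyset\ne Z\ne J$. Then $f$ has constant rank strictly between $0$ and $|J|$. Since $f_*C=C_J$, its fibres form a Riemannian foliation of the round sphere $S_v$.

The tensor $f^*g$ is diagonal in the web of $\Ss$. Indeed, this is clear on the dense set of $v$ at which $\exp$ is a local diffeomorphism and $\exp v$ is regular, and it extends by continuity. So the orthogonal complement of the foliation is a sum of eigenlines, and is integrable. Along a normal geodesic, the self-adjoint shape operator $W$ of the leaves then satisfies $W'+W^2+\mathrm{Id}=0$ for all time. This is impossible, as its trace blows up.

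So $Z=\emptyset$, which is the first alternative, or $Z=J$. In the latter case $J$ is a disjoint union of the closed sets $J\cap J_a$. If two of them were non-empty, (C2) would make $C_J$ locally a Riemannian product, whereas it has curvature one.
\end{proof}

\begin{Lemma}\label{l:uniq}
The tensor $C_J$ does not depend on the point $x$ used to define it.
\end{Lemma}

\begin{proof}
Let $C_J'\in\K_J$ come from another point $x'$. Take a small embedded sphere $\Sigma=\exp_xS_v$. By \eqref{eq:dom}, $C_J$ and $C_J'$ have the same image everywhere. So $\exp_{x'}$ maps some unit sphere onto $(\Sigma,C_J')$ by a local isometry. Every $C_J'$-geodesic on $\Sigma$ therefore closes up after length $2\pi$.

Let $\mu>0$ be the minimum of $C_J'$ on $\{C_J=1\}\subset T^*\Sigma$. The set where it is attained is invariant under the flow of $C_J$, and $\ddd C_J'=\mu\,\ddd C_J$ on it. So some great circle is a simple closed $C_J'$-geodesic, of length $2\pi/\sqrt\mu$. Hence $\mu\ge1$. Thus $C_J'\ge C_J$ on $\Sigma$, and then everywhere by Lemma \ref{l:exp}. Now exchange $x$ and $x'$.
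\end{proof}

By Lemma \ref{l:dich}, two spherical sets are nested or disjoint. We call the maximal ones {\it colours}, and the indices that lie in no colour {\it principal}. Let $T$ be the set of principal indices and put $\A=\bigoplus\K_J$, the sum over all colours.

Again by Lemma \ref{l:dich}, a chart of Theorem \ref{thm:local} is a product of factors of two kinds.
\begin{itemize}
\item A {\it principal factor} is a model whose radial indices are principal and whose angular indices, if there are any, form a colour $J$. In this case $\K_J=\Ss$ and $C_J=C$ in the chart. This holds on the leaf used in Step 1 by Lemmas \ref{l:exp} and \ref{l:uniq}, and then everywhere by (C1).
\item For each remaining colour $J$, the product of its blocks is a factor on which $C_J$ is locally the cometric of a unit sphere.
\end{itemize}
The {\it principal coordinates} of the chart are the coordinates of the principal factors, with $z$ replaced by $|z|$ whenever $m\ge2$.

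\begin{Lemma}\label{l:div}
In a sufficiently small chart, each $K\in\K$ can be written as
$$K=\sum_a(\alpha_aH_a+\beta_aP_a)+A .$$
Here $a$ runs over the principal factors, $H_a$ and $P_a$ are the model tensors, and $\beta_a$ is present only for paraboloids. The functions $\alpha_a,\beta_a$ and the $\A$-valued function $A$ are smooth and depend only on the principal coordinates. At each point, $K\mapsto(\alpha,\beta,A)$ is an isomorphism $\K\to\R^T\oplus\A$.
\end{Lemma}

\begin{proof}
Apply (C2) to the union of the colours. The principal components of $K$ depend only on the principal coordinates, and so does the element of $\A$ that gives the rest of $K$.

In each cone or paraboloid put $z=\rho u$, with $\rho\in\R$ and a fixed generic unit vector $u$. For a line or a cone, let $\alpha_a$ be the radial component of $K$. For a paraboloid, diagonality says that $\rho(K^{yy}-K^{\rho\rho})=2yK^{y\rho}$, and we put
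$$\alpha_a=K^{yy},\qquad \beta_a=2K^{y\rho}/\rho.$$
These functions are smooth, and they are even in each $\rho$ for which $m\ge2$. So they are smooth on the chart.

The remainder $R=K-\sum(\alpha_aH_a+\beta_aP_a)$ is smooth and has no principal components. The angular parts of $H_a$ and $P_a$ are multiples of $C$. So at regular points $R$ is the value of an element $A=\sum A_J\in\A$ that depends only on the principal coordinates.

If $J$ is a factor of the second kind, evaluation at a regular point of that factor shows that $A_J$ is smooth. Otherwise, the component of $R$ along $\R^m$ at $z=\rho u$ is the value of $\rho^2A_J$ at $u$. It is smooth and even in $\rho$. It vanishes at $\rho=0$, because by continuity it annihilates every vector there. Hence $A_J$ is smooth in this case too.

At the centre, the map in the statement is the identity on $\A$. The tensors with leading terms $H_a$ give all values of $\alpha$. Those with leading terms $P_a$ have $\alpha=0$ and give all values of $\beta$. So the map is an isomorphism at the centre, and hence nearby.
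\end{proof}

\subsection{A flat orbifold}

Flat structures with branch points were used for surfaces in \cite{Ko} and for proper systems in \cite{Ki2}. We can now construct one in general, on the quotient by the spheres.

Fix a colour $J$. Each chart gives a map $u_J$ to $S^{|J|}$, defined where $C_J\ne0$. It is either $z/|z|$ or a local isometry of the factor $J$. On overlaps these maps differ by locally constant orthogonal transformations. As $\tM$ is simply connected, they can be chosen to define a global map $u_J$. By (C1), it identifies $\K_J$ with a St\"ackel system on the round $S^{|J|}$.

The composition $u_J\circ f$, when defined, is a local isometry of unit spheres, so it is bijective. Thus $u_J$ maps each leaf $f(S_v)$ that is not a point diffeomorphically onto $S^{|J|}$. Rotating the leaves defines an action of $SO(|J|+1)$, which is smooth by the form of the charts. The actions for different colours commute and preserve each other's maps $u_J$.

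Let $Q$ be the quotient of $\tM$ by the product of these groups. Two points of a chart lie in the same orbit exactly when their principal coordinates agree. The space $Q$ is simply connected, as the group is compact and connected \cite[II.6.3]{Br}.

Choose a Euclidean norm on $\K/\A$. For $i\in T$, let $\bar\varphi_i$ be the class of $\varphi_i$, and set
$$\ddd s_i^2=|\bar\varphi_i|\,(\ddd x^i)^2,\qquad e_i=\bar\varphi_i/|\bar\varphi_i| .$$
These do not depend on the choice of $x^i$, and $\sum\ddd s_i^2$ is a flat metric on the regular part of $Q$. We examine it in a chart, using Lemma \ref{l:div}.

For a line or a cone, $\bar\varphi_i$ is the class with $\alpha_a=1$ and all other $\alpha,\beta$ zero. It is smooth and non-zero, and for a cone it is even in $\rho$. So $s_i$ is a coordinate on a line. On a cone, a smooth radial change of chart gives $|z|=|s_i|$.

On a paraboloid, $\partial_{\lambda^\pm}^2=\frac14H_a+\frac1{2\lambda^\pm}P_a$ modulo angular terms. Evaluate this on the axis, where the non-zero one of $\lambda^\pm$ equals $2y$. We obtain
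$$\bar\varphi_\pm=\psi(\lambda^\pm)/\lambda^\pm$$
with a single smooth curve $\psi$ such that $\psi(0)\ne0$. Hence $s_\pm^2=|\lambda^\pm|\,\kappa(\lambda^\pm)^2$ with a single smooth $\kappa>0$. By Glaeser's theorem \cite{Gl}, smooth symmetric functions of $\lambda^\pm$ are smooth functions of $\lambda^++\lambda^-=2y$ and $\lambda^+\lambda^-=-|z|^2$. So $\bigl(\frac12(s_+^2-s_-^2),\ \kappa(\lambda^+)\kappa(\lambda^-)z\bigr)$ is a new smooth chart. Denoting it again by $(y,z)$, we have
\begin{equation}\label{eq:par}
y=\tfrac12(s_+^2-s_-^2),\qquad |z|=|s_+s_-|.
\end{equation}
The same formulas show that $e_i$ is continuous, depends locally only on $s_i$, and has the following property.
\begin{itemize}
\item[$(*)$] At any point, $e_i=-e_j$ if $i\ne j$ lie in the same block. Vectors $e_i$ taken from different blocks are linearly independent.
\end{itemize}

Thus $Q$ is a flat orbifold. Its local groups are generated as follows. A cone contributes the reflection of $s_i$. A paraboloid with $m\ge2$ contributes the reflections of $s_+$ and of $s_-$. A paraboloid with $m=1$ contributes only their product, a half-turn.

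The deck transformations that preserve the numbering have finite index in $\pi_1(M)$. They act on $Q$ isometrically and cocompactly, so $Q$ is complete. A complete flat orbifold is a quotient of Euclidean space by a discrete group \cite[\S13.3]{Ra}. So $Q=\R^T/G$, where $G$ acts by maps $s_i\mapsto\pm s_i+\mathrm{const}$. Since $Q$ is simply connected, $G$ is generated by its point stabilisers \cite{Ar}, that is, by the above reflections and half-turns. On $\R^T$, each $e_i$ is a $G$-invariant function of $s_i$ alone.

\subsection{Walls and chains}

Call a hyperplane $s_i=b$ a {\it wall of direction $i$} if one of these generators acts on $s_i$ by reflection in $b$. A wall is a {\it mirror} if the reflection in it belongs to $G$. Along a mirror, $i$ is a radial index of a block with $m\ge2$. The colour of that block is locally constant, so each mirror has a colour.

Two walls $s_i=b$ and $s_j=b'$ with $i\ne j$ are {\it joined} if $e_i(b)=-e_j(b')$. By $(*)$, this means that $i$ and $j$ share a block at some point of their intersection, and then at every point of it. The local models give three rules.
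\begin{itemize}
\item[(W1)] Two joined walls are either mirrors of the same colour, or neither is a mirror and $G$ contains the half-turn about their intersection. Every wall that is not a mirror is joined to some wall.
\item[(W2)] Mirrors of the same colour and different directions are joined.
\item[(W3)] All walls joined to a given wall have the same direction. Otherwise three principal indices would share a block at a triple intersection.
\end{itemize}

\begin{Lemma}\label{l:walls}
If there is a wall of direction $i$, then the walls of this direction form an infinite arithmetic progression with two $G$-orbits. Moreover, $G$ contains a non-trivial translation of $s_i$ alone.
\end{Lemma}

\begin{proof}
The group $G$ acts on $s_i$ through the group generated by the reflections in these walls. Two walls in one orbit have the same value of $e_i$. So they are both mirrors, or both are joined to the same wall by half-turns. In either case $G$ contains the translation of $s_i$ by twice their distance.

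Since $G$ is discrete, so is the group by which it acts on $s_i$. The walls therefore form a progression, unless there is only one, say $s_i=b$. In that case $|s_i-b|$ would be an unbounded continuous function on $Q$, invariant under a cocompact group.
\end{proof}

Call these two orbits the {\it ends} of the direction $i$. Being joined and having a given colour are properties of ends. Divide the ends into {\it classes} by the equivalence relation generated by being joined or having the same colour.

By (W1)--(W3) and the definition of joining, a class involves at most two directions, and any two of its ends with different directions are joined. Each colour belongs to exactly one class. Form a graph whose vertices are the directions with walls and whose edges are the classes involving two directions. Each vertex has degree at most two.

\begin{Lemma}\label{l:cycle}
This graph has no cycles, including cycles of length two.
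\end{Lemma}

\begin{proof}
Suppose that $1,\dots,k$ is a cycle. Choose neighbouring walls $s_i=b_i$ and $s_i=b_i'$ such that $e_i(b_i')=-e_{i+1}(b_{i+1})$, with indices modulo $k$. Fix the other coordinates off the walls, and consider the segment from $(b_i)$ to $(b_i')$.

No two principal indices share a block on this segment. So $\det(e_i)_{i\in T}$ does not vanish on it, by $(*)$. But its values at the endpoints differ by $k$ changes of sign and a cyclic permutation, that is, by the factor $(-1)^k(-1)^{k-1}=-1$.
\end{proof}

So each component of the graph is a chain. Number its directions by $1,\dots,k$, and give the number $c$ to the class that joins $c$ and $c+1$.

If $k\ge2$, the remaining end of direction $1$ either forms a class by itself, which we number $0$, or belongs to class $1$. In the second case we say that direction $1$ is {\it folded}. In the same way, either there is a class $k$ or direction $k$ is folded. If $k=1$, there are two classes $0$ and $1$, or a single class $1$, in which case the direction is folded.

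Put $m_c=|J|+1$ if class $c$ has colour $J$. Put $m_c=1$ if it has no colour or is absent. By (W1), a class that involves only one direction has a colour. Hence $m_0+\dots+m_k\ge3$.

\subsection{Construction of the diffeomorphism}

For each chain choose $a_0<\dots<a_k$. Then choose smooth functions $\lambda_i(s_i)\in[a_{i-1},a_i]$, even about every wall, with the following properties.
\begin{itemize}
\item Near a wall $s_i=b$ of class $c$ we have $\lambda_i=a_c\pm(s_i-b)^2$.
\item If $i$ is not folded, then $\lambda_i$ has no critical points between walls.
\item If $i$ is folded, then $\lambda_i$ has exactly one critical point between neighbouring walls. It is non-degenerate, and the critical value is the number $a_0$ or $a_k$ of the absent class.
\end{itemize}
Let $\sigma_{ci}(s_i)$ be a smooth square root of $|a_c-\lambda_i|$. It is odd about the walls of class $c$ and even about the other walls. Put
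$$r_c=\prod_{c'\ne c}|a_c-a_{c'}|^{-1/2}\prod_{i=1}^k\sigma_{ci},\qquad
z_c=\begin{cases}r_c,&m_c=1,\\ |r_c|\,u_J,&\text{class $c$ has colour }J.\end{cases}$$
The functions $|r_c|$ are $G$-invariant. If $m_c=1$, then $r_c$ is invariant as well, because a generator of $G$ changes the sign of two of its factors or of none. So the $z_c$ are defined on $\tM$. They satisfy \eqref{eq:ell}, and hence $\sum|z_c|^2=1$ by Lagrange interpolation. The $l$ coordinates $s_i$ that have no walls are also $G$-invariant. Together they give a map
$$\Phi:\tM\to X=S^{n_1}\times\dots\times S^{n_q}\times\R^l,$$
with one sphere of dimension at least two for each chain. We have $\dim X=|T|+\sum|J|=n$.

{\it The map $\Phi$ is smooth.} On a cone of class $c$ we have $|\sigma_{ci}|=|z|$, and $\lambda_i=a_c\pm|z|^2$. On a paraboloid of class $c$, formula \eqref{eq:par} gives, after changing the sign of $y$ if necessary,
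$$\lambda_c+\lambda_{c+1}=2a_c+2y,\qquad(\lambda_c-a_c)(\lambda_{c+1}-a_c)=-|z|^2 .$$
In both cases, up to a constant orthogonal map, $z_c$ is the chart coordinate $z$ times a smooth non-vanishing function. The contribution of this factor to the other $r_{c'}$ is a smooth non-vanishing function of $y$ and $|z|^2$. On lines and on factors of the second kind, smoothness is clear.

{\it The map $\Phi$ is a local diffeomorphism.} We recover the chart coordinates smoothly from the $z_c$. By \eqref{eq:ell}, the $\lambda_i$ are the roots of a polynomial whose coefficients are smooth on the sphere. A double root $\lambda_c=\lambda_{c+1}$ occurs exactly on the intersection of two joined walls. Simple roots are smooth on the sphere, and so are the sum and the product of a colliding pair.

This gives $y$ for each paraboloid, and $s_i$ wherever $\lambda_i'\ne0$. Dividing $z_c$ by a smooth non-vanishing function gives $z$ for each cone and paraboloid. In the same way it gives $s_i$ for a line on which $\sigma_{ci}$ has a zero. Finally, $u_J=z_c/|z_c|$ gives coordinates on the factors of the second kind.

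The map $\Phi$ is proper, because $\tM\to Q$ is proper and $Q\to\R^l$ is proper by Lemma \ref{l:walls}. So $\Phi$ is a covering. Since $X$ is simply connected, $\Phi$ is a diffeomorphism. By construction, it takes the web of $\K$ to the web of the standard system $\K^*$ built from the numbers $a_c$ and the systems $\K_J$.

The deck transformations that preserve all indices and all ends form a subgroup of finite index. They preserve the $\lambda_i$, multiply each $r_c$ by a constant sign, and change each $u_J$ by an orthogonal map. They also act isometrically on $\R^l$. So they are isometries of $X$.

A finite cover of $M$ thus has a metric of non-negative curvature with universal cover $X$. By Cheeger and Gromoll \cite[Theorem 9.2]{CG}, a further finite cover is diffeomorphic to the product of the compact factor of $X$ and a torus. Theorem \ref{thm:global} is proved.

\section{Proof of Theorems \ref{thm:metrics} and \ref{thm:sym}}

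Identify $\tM$ with $X$. The systems $\K$ and $\K^*$ have the same web, and both contain $\A$. The proof of Lemma \ref{l:div} uses only these data and Lemma \ref{l:cone}, so it applies to both systems in the same charts. Hence the bases of both are related to the same local collection of tensors by smooth invertible matrices. This gives \eqref{eq:U} locally, with a smooth invertible $U$. The matrix $U$ is unique at regular points, so it is globally defined.

At regular points write $\varphi_i=\sum_b\varphi_{ib}(x^i)K_b$. Then
$$K_a^*=\sum_i(K_a^*)^{ii}p_i^2=\sum_b\Bigl(\sum_i(K_a^*)^{ii}\varphi_{ib}(x^i)\Bigr)K_b,$$
so the columns of $U$ are separable potentials.

Conversely, if the columns of an invertible $U$ have this form, then \eqref{eq:U} gives $p_i^2=\sum_b\varphi_{ib}(x^i)K_b$. So the $K_b$ commute in both senses at regular points, and everywhere by continuity. This proves Theorem \ref{thm:metrics}.

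Now let $M$ be as in Theorem \ref{thm:sym}. Killing tensors are parallel sections of an analytic connection. As for Killing fields \cite{No}, local ones therefore extend to the simply connected manifold $M$. The commutation relations extend by analyticity, and Theorem \ref{thm:global} gives the first claim.

For the second claim we show by induction on $n$ that a St\"ackel system on a closed simply connected manifold admits a local reflection in a hypersurface that preserves each of its tensors. Such a system has a wall, since $l=0$. So some chart has a principal factor that is a cone or a paraboloid.

There is a linear reflection of its $\R^m$ that preserves each element of $\Ss$. For $m\le2$ any reflection does. For $m\ge3$ apply the induction hypothesis to $S^{m-1}$, whose local isometries are linear. Let this reflection act on the coordinate $z$ of the chart. It preserves each $\K$-valued form $\varphi_i\,(\ddd x^i)^2$. For the angular indices of this factor this is because it preserves $\Ss=\K_J$. For the other indices it is because it preserves the separating coordinates. By \eqref{eq:st}, it preserves every element of $\K$, which completes the induction.

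In particular, $M$ contains a totally geodesic hypersurface. An irreducible symmetric space with this property has constant curvature \cite{CN}. This completes the proof of Theorem \ref{thm:sym}.

\end{document}
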